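\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{rem}[defn]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\g}{{\gamma}}
\newcommand{\ep}{{\varepsilon}}
\newcommand{\NC}{{\mathcal N_C}}
\newcommand{\NB}{{\mathcal N_B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}[1]{\langle #1 \rangle}

\title{\bf The excess number of percolation clusters on a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
We consider the constant term in the mean number of critical percolation clusters on a large torus, predicted by Kleban and Ziff \cite{KZ}. For square-lattice tori with $V$ vertices and modulus $\tau$ we prove that (i) the mean number of bond percolation clusters is $\frac{3\sqrt3-5}{2}V+b(\tau)+o(1)$, where $b$ is the predicted modular invariant function, (ii) the analogous formula holds for the self-dual random-cluster model with any $0<Q<4$, and (iii) the normalized partition function converges, together with its derivative in $Q$, to the Coulomb gas expression of \cite{DSZ}.

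The main step is a first-order differential equation for the limiting eigenvalues of the transfer matrix. Combined with the symmetry $\tau\to-1/\tau$, it determines them from their values at the free-fermion point.
\end{abstract}

\section{Introduction}

The mean number of clusters in critical percolation on a torus is, to leading order, proportional to the number $V$ of sites. For bond percolation on the square lattice the constant of proportionality was found by Temperley and Lieb \cite{TL} as an integral, which was evaluated in \cite{ZFA}. In the latter work Ziff, Finch and Adamchik also measured the next term, the ``excess cluster number", and found that it depends only on the shape of the torus. For a square it is about $0.884$. Kleban and Ziff \cite{KZ} then predicted that the number $\NC$ of clusters satisfies
\begin{equation}\label{conj}
\mathbb E\,\NC=\frac{3\sqrt3-5}{2}\,V+b(\tau)+o(1),
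\end{equation}
where $b$ is an explicit modular invariant function of the modulus $\tau$. (Rectangular tori are treated in \cite{KZ} and twisted ones in \cite{ZLK}.)

That prediction rests on two assumptions. The first is that the partition function of the critical $Q$-state Potts model, divided by its bulk part, tends to the Coulomb gas expression of Di Francesco, Saleur and Zuber \cite{DSZ}. The second is that this limit may be differentiated in $Q$ at $Q=1$. The second does not follow from the first. The logarithm of the partition function is convex in $\log Q$, but convexity is lost when the bulk term of order $V$ is subtracted.

Several related results are known. On the infinite cylinder, where only the leading eigenvalue of the transfer matrix contributes, Povolotsky \cite{P} computed the cluster density exactly and recovered the correction predicted in \cite{KZ}. The free energy of the associated six-vertex model is derived rigorously in \cite{DKKMT}, and finite-size corrections for particle-hole states of the XXZ chain in \cite{K}. Recently the six-vertex height function in the plane was shown to converge to the Gaussian free field \cite{DKLM, O1}, and conformal invariance of square-lattice random-cluster interfaces was obtained in \cite{O2}. None of these results evaluates $b(\tau)$, which involves the derivatives of all low-lying eigenvalues. As far as we know, the predicted value has not been established for any lattice or any shape of torus.

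In this work we prove (\ref{conj}), and its analog for every $0<Q<4$. The proof uses neither the Bethe ansatz nor the results of the preceding paragraph.

Proposition \ref{PropOmega} expresses the derivative of an arbitrary eigenvalue through a function of two spectral parameters, which is antisymmetric and almost antiperiodic. This is an approximate form of the reduced quantum Knizhnik-Zamolodchikov equation \cite{JM, AK}. Its error term is a fused monodromy matrix \cite{KRS}, which we bound in operator norm. Functional equations of this kind are a standard source of finite-size corrections in the physics literature (see \cite{KP, BJMS}). Marked rows with widely separated spectral parameters are also used, in infinite volume, in \cite{O1}.

Theorem \ref{ThmHJ} shows that the derivative factorizes in the limit, so that the limiting eigenvalues satisfy a Hamilton-Jacobi equation. The mechanism resembles Zamolodchikov's factorization \cite{Z} of the product of two conserved currents.

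Theorem \ref{ThmSpec} is a uniqueness result. It shows that this equation, with the symmetry that exchanges the two periods of the torus, determines the whole low-lying spectrum.

Theorems \ref{ThmQ} and \ref{ThmMain} are the main results. They give the convergence of the differentiated partition function, and (\ref{conj}).

\section{Partition functions}

Fix a sublattice $\Gamma$ of finite index in $\Z^2$. We consider the torus $\Z^2/n\Gamma$, which has $V$ vertices and $2V$ edges, as $n\to\infty$. For a set of edges, let $\NB$ be its size and $\NC$ its number of clusters, isolated vertices included. The self-dual random-cluster model gives this set a probability proportional to $Q^{\NC+\NB/2}$. We write $Z_n(Q)$ for the sum of these weights. The case $Q=1$ is critical bond percolation. Set
$$\sqrt Q=2\cos\g, \qquad 0<\g<\pi/2.$$

The midpoints of the edges form the medial lattice, which we rotate and rescale to become $\Z^2$. Its periods have a basis $(L,0)$, $(t,M)$ proportional to $n$, where $L,M>0$, both $L$ and $t+M$ are even, and $LM=2V$. The modulus of the torus is $\tau=(t+iM)/L$.

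Let $\eta$ be the Dedekind eta function. For integers $m,m'$ put $d:=\gcd(m,m')$, with $\gcd(0,0)=0$, and define
\begin{align}
Z_{m,m'}(\g,\tau)&:=\frac1{|\eta(\tau)|^2}\sqrt{\frac{\pi-\g}{\pi\im\tau}}\,
\exp\Big(-(\pi-\g)\frac{|m\tau+m'|^2}{\im\tau}\Big), \label{Zmm}\\
\mathcal Z(Q,\tau)&:=\sum_{m,m'}Z_{m,m'}(\g,\tau)\Big(\cos 2\g d+\frac{Q-1}2(-1)^d\Big). \label{ZCG}
\end{align}
This is the function of \cite{DSZ}. It is invariant under SL$_2(\Z)$, because $\sqrt{\im\tau}\,|\eta(\tau)|^2$ is invariant and the group permutes the pairs $(m,m')$ with a given $d$. Let $\varpi(l)$ be the number of partitions of $l$, and for $s\in\Z$, $l\ge0$ set
\begin{equation}\label{parab}
\mathcal E_{m,s,l}(\g,\phi):=-\frac\pi6+(\pi-\g)m^2+\frac{(\phi+\pi s)^2}{\pi-\g}+2\pi l.
\end{equation}
Poisson summation in $s$ gives, with $p=ms+l-l'$,
\begin{equation}\label{Poisson}
\sum_{s,l,l'}\varpi(l)\varpi(l')\,e^{-\mathcal E_{m,s,l+l'}\im\tau-2i(m\phi+\pi p)\re\tau}
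=\sum_{m'}Z_{m,m'}\,e^{2im'\phi}.
\end{equation}

We next introduce the six-vertex model. Fix $\g_0>0$ and let $\g_0\le\g\le\pi/2$. The positive constants $C$, $\delta$, and those implied by $\ll$ and $O$, depend only on $\g_0$ unless we say otherwise. For $\theta\in\C$ put
$$a:=\sin\Big(\g-\frac{\g\theta}\pi\Big),\quad a':=\sin\Big(\g+\frac{\g\theta}\pi\Big),\quad b:=\sin\frac{\g\theta}\pi,\quad c:=\sin\g,$$
so that $aa'=c^2-b^2$. For $0<\re\theta<\pi$ define
$$\log\kappa(\theta):=\frac1{2\pi}\int_{-\infty}^\infty\frac{\log\big(c^2+\sinh^2(\g x/\pi)\big)}{\sin(\theta-ix)}\,dx .$$
Moving the contour shows that $\kappa$ is holomorphic and nonzero for $-\pi<\re\theta<2\pi$, and that $\kappa(\pi-\theta)=\kappa(\theta)$ and $\kappa(\theta)\kappa(\theta+\pi)=aa'$. Thus $\kappa$ is meromorphic in $\C$, with real zeros and poles. On $\C^2\otimes\C^2$, with basis $++,+-,-+,--$, let
$$R(\theta):=\frac1{\kappa(\theta)}\begin{pmatrix}a&0&0&0\\0&b&c&0\\0&c&b&0\\0&0&0&a\end{pmatrix},
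\qquad G(\theta):=R(\theta)^{-1}\partial_\g R(\theta).$$
Derivatives in $\g$ are always taken at fixed $\theta$. We write $R_{ij}$ $(i,j=\pm)$ for the blocks with respect to the first factor. One checks directly that $R(0)$ is the permutation $P$, that $R(\theta)$ is unitary for $\re\theta=0$, and that
\begin{equation}\label{cross}
\begin{gathered}
R(\theta)^{-1}=R(-\theta),\qquad R(\theta+\pi)_{-i,-j}=R(-\theta)_{ji},\\
R(\theta)_{ij}^*=R(\pi-\bar\theta)_{-i,-j}.
\end{gathered}
\end{equation}
Also, $G$ is odd and commutes with $R$ and $P$.

The numerator in the integral above is $2\g|x|/\pi-\log4$, up to an exponentially small error. Hence $\log\kappa=\mp i\g(\theta/\pi-1/2)-\log2+O(e^{-\delta|\im\theta|})$ as $\im\theta\to\pm\infty$ with $|\re\theta|\le2\pi$, and this may be differentiated in $\g$. In terms of Pauli matrices,
\begin{equation}\label{Rinf}
R=e^{\mp\frac i2(\pi-\g)\sigma^z\otimes\sigma^z}+O(e^{-\delta|\im\theta|}),\qquad
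G=\pm\frac i2\,\sigma^z\otimes\sigma^z+O(e^{-\delta|\im\theta|}).
\end{equation}

For even $L$ and real $\phi$, and with $0$ labelling an auxiliary copy of $\C^2$, set
$$U(\theta):=e^{i\phi\sigma_0^z}R_{0L}(\theta)\cdots R_{01}(\theta),\qquad T:=\tr_0U,\qquad S:=\tr_0\sigma_0^zU=-i\partial_\phi T.$$
The entries $U_{ij}$ act on $(\C^2)^{\otimes L}$. The Yang-Baxter equation (\cite{B}, Ch.\ 9) gives
\begin{equation}\label{YB}
R_{00'}(\theta-\xi)\,U_0(\theta)U_{0'}(\xi)=U_{0'}(\xi)U_0(\theta)\,R_{00'}(\theta-\xi),
\end{equation}
so the $T(\theta)$ commute. By (\ref{cross}), $U(\theta)_{ij}^*=U(\pi-\bar\theta)_{-i,-j}$ and $T(\theta)^*=T(\pi-\bar\theta)$. Each {\it sector} $\sum\sigma_j^z=2m$ therefore has an orthonormal basis of common eigenvectors. ``Eigenvector" will mean a member of this basis, and $\Tr_m$ is the trace over the sector.

We have $U(0)=P_{01}T(0)$, where $T(0)$ is the cyclic shift to the right followed by $e^{i\phi\sigma_1^z}$. The operator $H:=-L\,T(0)^{-1}T'(0)$ is the XXZ Hamiltonian
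\begin{equation}\label{H}
H=L^2\frac{\kappa'(0)}{\kappa(0)}-\frac{\g L}{\pi\sin\g}\sum_{j=1}^L\Big(\sigma_j^+\sigma_{j+1}^-+\sigma_j^-\sigma_{j+1}^+-\frac{\cos\g}2(1+\sigma_j^z\sigma_{j+1}^z)\Big),
\end{equation}
with $\sigma^\pm_{L+1}=e^{\pm2i\phi}\sigma_1^\pm$ and $\sigma^z_{L+1}=\sigma^z_1$. For an eigenvector $\psi$ we write $\av A:=\av{\psi,A\psi}$ and
$$\Lambda(\theta):=\av{T(\theta)},\qquad E:=\av H,\qquad \Delta:=-L\log|\Lambda(\pi/2)|.$$

Finally, let $Z^{(n)}_{m,m'}$ be the total weight, for the vertex weights $R(\pi/2)$, of the six-vertex configurations on the medial torus with a net number $2m$ of arrows crossing the first period upward and $2m'$ crossing the second from left to right. Then
\begin{equation}\label{trace}
\Tr_m\,T(0)^{-t}\,T(\pi/2)^M=\sum_{m'}Z^{(n)}_{m,m'}\,e^{2im'\phi}.
\end{equation}
The link with clusters is the following identity from \cite{BKW, DSZ}.

\begin{prop}\label{PropBKW}
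With $f(\g):=\log\kappa(\pi/2)-\log\sin(\g/2)$,
$$Q^{-V/2}e^{-2Vf(\g)}Z_n(Q)=\sum_{m,m'}Z^{(n)}_{m,m'}\Big(\cos2\g d+\frac{Q-1}2(-1)^d\Big).$$
\end{prop}
\begin{proof}
The boundaries of the clusters are loops on the medial lattice. By Euler's formula their number is $2\NC+\NB-V-2g$, where $g=1$ if some cluster has a neighborhood of genus one and $g=0$ otherwise. Give each contractible loop the weight $\sqrt Q$, and let $e^{2Vf}w_j$ be the total weight of the configurations with $j$ non-contractible loops. If $j>0$ then $g=0$. If $j=0$, a unit translation of the medial lattice exchanges clusters with dual clusters, and so exchanges $g=0$ with $g=1$. The left side is thus $\sum_jQ^{j/2}w_j+\frac12(Q-1)w_0$.

Now orient the loops, and give each left or right turn the weight $e^{\pm i\g/4}$. A contractible loop receives $2\cos\g$ in total, and each orientation of a non-contractible loop receives $1$. Forgetting how arrows are paired at the vertices gives six-vertex weights $1,1,2\cos(\g/2)$, which are $e^f$ times those of $R(\pi/2)$. The non-contractible loops are parallel and primitive, so their orientations sum to $\pm2d$. Hence, for every $x$,
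\begin{equation}\label{wj}
\sum_j(2\cos x)^jw_j=\sum_{m,m'}Z^{(n)}_{m,m'}\cos2xd .
\end{equation}
Take $x=\g$ and $x=\pi/2$.
\end{proof}

\section{Functional equations}

Set
$$\ep(x):=\exp\big(-\tfrac12Le^{-|x|}\big),\qquad \beta:=|\log\cos\g|,\qquad \ep_1(x):=e^{\beta/2}\ep(x).$$
Estimates involving $\beta$ or $\ep_1$ are asserted only for $\g<\pi/2$. For $\theta=\rho+ix$ we have $|\tan(\theta/2)|^2=(\cosh x-\cos\rho)/(\cosh x+\cos\rho)$. Thus $|\tan(\theta/2)|^L\le\ep(x)$ if $|\rho|\le\pi/4$. We write $e_{ij}$ for the matrix units on the space $0$.

\begin{lem}\label{LemNorm}
(i) If $0\le\re\theta,\re\xi\le\pi$, then $\|U(\theta)_{ij}\|\le1$ and
\begin{equation}\label{comm}
\|[S(\theta),T(\xi)]\|\ll e^{-\delta|\im(\theta-\xi)|}.
\end{equation}
(ii) If $|\re\theta|\le\pi/4$, then $B(\theta):=T(\theta)T(\theta+\pi)-1$ satisfies
\begin{equation}\label{inv}
\|B\|+\|\partial_\phi B\|\ll|\tan(\theta/2)|^L,\qquad \|\partial_\g B\|\ll L\,\ep_1(\im\theta),
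\end{equation}
and, in operator norm,
\begin{equation}\label{fus}
U(\theta+\pi)_{-i,-j}\,U(\theta)=T(\theta+\pi)\,U(\theta)\,e_{ij}+O(\ep_1(\im\theta)).
\end{equation}
\end{lem}
\begin{proof}
(i) On $\re\theta=0$ the matrix $U$ is unitary, and its entries on $\re\theta=\pi$ are the adjoints of those on $\re\theta=0$. It is bounded in the strip by (\ref{Rinf}), so the first claim follows from the Phragm\'en-Lindel\"of principle. By (\ref{YB}), with $R=R_{00'}(\theta-\xi)$,
$$[S(\theta),T(\xi)]=\tr_{00'}(\sigma_0^z-R^{-1}\sigma_0^zR)\,U_0(\theta)U_{0'}(\xi),$$
and (\ref{Rinf}) gives (\ref{comm}).

(ii) By continuity we may take $\g<\pi/2$. Regard $A\mapsto R(\theta)^{-1}(A\otimes1)R(\theta)$ as a matrix on End$(\C^2)$ whose entries are operators on the second factor. It fixes $A=1$. Put $w:=c\sqrt{2\cos\g}$ and $P_\pm:=(1\pm\sigma^z)/2$. Multiplying out, we find that on End$(\C^2)/\C1$, in the basis $\sigma^+$, $(\frac12\cos\g)^{1/2}\sigma^z$, $\sigma^-$, it acts by
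$$F=\frac b{aa'}\begin{pmatrix}a'P_+-aP_-&-w\sigma^-&0\\ w\sigma^+&-b&-w\sigma^-\\ 0&w\sigma^+&a'P_--aP_+\end{pmatrix}.$$
As an operator on $\C^3\otimes\C^2$, the matrix in parentheses splits into two $1\times1$ blocks $a'$ and two $2\times2$ blocks with diagonal entries $-a,-b$ and off-diagonal entries $\pm w$. Note that $w^2=\sin^2(3\g/2)-\sin^2(\g/2)$. On $\re\theta=\pi/2$ we therefore have $b=\bar a$ and $|a|^2+w^2=|a'|^2$, so $F$ is unitary there. After transposition in $\C^2$ the $1\times1$ blocks are $-a$, and the $2\times2$ blocks have diagonal entries $a',-b$. On $\re\theta=-\pi/2$ we have $-b=\overline{a'}$ and $|a'|^2+w^2=|a|^2$, so the transposed operator is unitary there.

Transposing at all sites preserves the norm of each entry of a product $F_1\cdots F_k$ over distinct sites. These entries thus have norm at most $1$ on both lines. They are bounded and holomorphic between the lines, and vanish to order $k$ at $\theta=0$. By the Schwarz lemma their norms are at most $|\tan(\theta/2)|^k$.

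The map $A\mapsto U^{-1}(A\otimes1)U$ fixes $1$, and acts on the quotient by $F_1\cdots F_L\operatorname{diag}(e^{-2i\phi},1,e^{2i\phi})$. Also
$$U(\theta+\pi)_{-i,-j}=(U(\theta)^{-1})_{ji},$$
since this holds for $\re\theta=0$. The trace of the map is therefore $T(\theta+\pi)T(\theta)$, and $B$ is its trace on the quotient. As $\|\partial_\g F\|\ll e^{\beta/2}$, we obtain (\ref{inv}).

Returning to the basis $e_{ik}$ costs a factor $O(e^{\beta/2})$. So there are operators $D_{ik}$ with
$$U(\theta+\pi)_{-i,-j}\,U(\theta)_{kl}=(U^{-1}e_{ik}U)_{jl}=\delta_{jl}D_{ik}+O(\ep_1).$$
Summing over $i=j$ gives $T(\theta+\pi)U(\theta)_{kl}=D_{lk}+O(\ep_1)$. Eliminating $D$ gives (\ref{fus}).
\end{proof}

For an eigenvector $\psi$ we now define
$$\Omega(\theta,\xi):=\frac{\av{\tr_{00'}G_{00'}(\theta-\xi)\,U_0(\theta)U_{0'}(\xi)}}{\Lambda(\theta)\Lambda(\xi)}.$$

\begin{prop}\label{PropOmega}
We have $\Omega(\xi,\theta)=-\Omega(\theta,\xi)$ and
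\begin{equation}\label{HF}
\av{\partial_\g T(\theta)}=L\,\Lambda(\theta)\,\Omega(\theta,0).
\end{equation}
If $|\re\theta|\le1/2$, $0\le\re\xi\le\pi$, and either $\re\xi=\pi/2$ or $|\im(\theta-\xi)|\ge1$, then
\begin{equation}\label{qKZ}
\Omega(\theta,\xi)+\Omega(\theta+\pi,\xi)\ll\frac{\ep_1(\im\theta)}{|\Lambda(\theta)\Lambda(\theta+\pi)\Lambda(\xi)|}.
\end{equation}
\end{prop}
\begin{proof}
Antisymmetry follows from (\ref{YB}), because $G$ is odd and commutes with $R$ and $P$. Since $U_{0'}(0)=P_{0'1}T(0)$, we have $\Lambda(\theta)\Omega(\theta,0)=\av{\tr_0U(\theta)G_{01}(\theta)}$. This is the contribution of the first site to $\av{\partial_\g T}$. The other $L-1$ terms of $\partial_\g T$ are conjugate to it under powers of $T(0)$, which proves (\ref{HF}).

For (\ref{qKZ}) write $R=R_{00'}(\theta-\xi)$, $\tilde G=G(\theta-\xi+\pi)$, $U=U_0(\theta)$, $U'=U_{0'}(\xi)$ and $\tilde U_{ij}=U(\theta+\pi)_{-i,-j}$. Our assumptions ensure that $R^{\pm1}$, $\tilde G$ and $U'$ are bounded. By (\ref{YB}) and (\ref{fus}),
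\begin{align*}
\Lambda(\theta)\av{\tilde U_{ij}U'}&=\tr_0\av{\tilde U_{ij}U'U}=\tr_0R\av{\tilde U_{ij}UU'}R^{-1}\\
&=\Lambda(\theta+\pi)\tr_0R\av{UU'}e_{ij}R^{-1}+O(\ep_1).
\end{align*}
Multiply by the block $\tilde G_{-j,-i}$, which acts on $0'$, take the trace, and sum over $i,j$. Up to the stated error,
$$\Omega(\theta+\pi,\xi)=\frac1{\Lambda(\theta)\Lambda(\xi)}\tr_{00'}\av{UU'}\Big(\sum_{i,j}e_{ij}R^{-1}\tilde G_{-j,-i}\Big)R .$$
By (\ref{cross}), the $(i,k)$ block of the sum is
$$\sum_jR(\theta-\xi+\pi)_{-k,-j}\,\tilde G_{-j,-i}=\partial_\g R(\theta-\xi+\pi)_{-k,-i}=\partial_\g(R^{-1})_{ik}.$$
Since $\partial_\g(R^{-1})R=-G(\theta-\xi)$, the right side is $-\Omega(\theta,\xi)$.
\end{proof}

To exploit such relations, let $\D$ be the disc $|\theta|\le1/2$, and for $X\ge2$ let
$$W_X:=\{0\le\re\theta\le\pi,\ |\im\theta|\le X\}\cup\D\cup(\D+\pi).$$
We call a function $u$, holomorphic near $W_X$, {\it $A$-antiperiodic on $W_X$} if $|u|\le A$ on the two sides $\im\theta=\pm X$, and
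$$|u(\theta)+u(\theta+\pi)|\le Ae^{-4(X-|\im\theta|)}\qquad\text{on }\D\cup[-iX,iX].$$

\begin{lem}\label{LemCauchy}
If $u$ is $A$-antiperiodic on $W_X$, then $u(0),u'(0)\ll Ae^{-X}$, and for $\re\theta=\pi/2$, $|\im\theta|\le X-1$,
$$u(\theta)=u(0)\cos\theta+u'(0)\sin\theta+O(Ae^{-3(X-|\im\theta|)}).$$
\end{lem}
\begin{proof}
Indent the segment $[-iX,iX]$ along the left half of $\partial\D$. This path, its translate by $\pi$, and the two horizontal sides form a contour. For $\theta$ as in the statement, and also for $|\theta|\le1/4$,
$$u(\theta)=\frac1{2\pi i}\oint\frac{u(\zeta)\,d\zeta}{\sin(\zeta-\theta)}.$$
The two long sides combine into an integral of $u(\zeta)+u(\zeta+\pi)$. On the contour, with $\pm$ the sign of $\im\zeta$,
$$\frac1{\sin(\zeta-\theta)}=\mp2ie^{\pm i(\zeta-\theta)}+O(e^{-3(|\im\zeta|-|\im\theta|)}).$$
Hence $u(\theta)=\alpha\cos\theta+\alpha'\sin\theta+O(Ae^{-3(X-|\im\theta|)})$ with $\alpha,\alpha'\ll Ae^{-X}$. Applying this on $|\theta|\le1/4$ shows that $\alpha$ and $\alpha'$ differ from $u(0)$ and $u'(0)$ by $O(Ae^{-3X})$.
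\end{proof}

\section{Derivatives of the eigenvalues}

We first attach a size to each eigenvector. Let $\theta_j=\rho_j+ix_j$ be the zeros of $\Lambda$ in $0<\re\theta<\pi$. They are finite in number, because $\kappa^L\Lambda$ is a nonzero trigonometric polynomial, and they are symmetric under $\theta\to\pi-\bar\theta$. Put $\ell(x):=\log|\Lambda(ix)|^2$. Since $\log|\Lambda|$ grows at most linearly at $\pm i\infty$, the Poisson-Jensen formula for the strip reads
\begin{equation}\label{PJ}
\log|\Lambda(\theta)|=\sum_j\log\Big|\tan\frac{\theta-\theta_j}2\Big|+\re\frac1{2\pi}\int_{-\infty}^\infty\frac{\ell(x)\,dx}{\sin(\theta-ix)}.
\end{equation}
Define
$$N:=1+L\sum_je^{-|x_j|}\sin\rho_j+L\int_{-\infty}^\infty|\ell(x)|\,e^{-|x|}\,dx.$$

\begin{prop}\label{PropSize}
There is $\delta_0>0$ such that the following hold for every eigenvector $\psi$.
\begin{enumerate}
\item[(i)] $\min(E,\Delta)\ge\delta N-C$.
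\item[(ii)] If $X\ge3$ and $e^X\le\delta_0L/N$, then for one choice of sign (the sign of $\psi$) the function $\log(\pm\Lambda)$ is bounded by $1/10$ and is $O(1)$-antiperiodic on $W_X$. In particular, if $N$ stays bounded as $L\to\infty$, then $E$ stays bounded, $\Delta-E\to0$, and $\pm\Lambda(0)=1+O(N/L)$.
\item[(iii)] Let $\chi$ be an eigenvector in the same sector $m$, with eigenvalue $\Lambda_\chi$. Suppose that $\psi$ and $\chi$ satisfy the hypothesis of (ii), have the same sign, and have $\Lambda_\chi(0)=\Lambda(0)$. Then for $\re\theta=\pi/2$, $|\im\theta|\le X-1$,
\begin{equation}\label{Smat}
\frac{2\av{\chi,S(\theta)\psi}}{\Lambda(\theta)+\Lambda_\chi(\theta)}
=\frac{2m\av{\chi,\psi}\cos\theta+i\av{\chi,\partial_\phi H\psi}\sin\theta}L+O(e^{-3(X-|\im\theta|)}).
\end{equation}
\item[(iv)] $|m|+|\av{\partial_\phi H}|\ll N$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Evaluating (\ref{PJ}) at $\pi/2$, and differentiating it at $0$, gives
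\begin{align*}
\frac\Delta L&\ge\sum_j\frac{\sin\rho_j}{\cosh x_j}-\frac1{2\pi}\int\frac{\ell(x)\,dx}{\cosh x},\\
\frac EL&=\sum_j\frac{\sin\rho_j\cosh x_j}{\sin^2\rho_j+\sinh^2x_j}-\frac1{2\pi}\int\frac{\ell(x)\cosh x\,dx}{\sinh^2x}.
\end{align*}
Now $e^{\ell(x)}=1+\av{B(ix)}$. By (\ref{inv}) the positive part of $\ell$ is $O(|\tanh(x/2)|^L)$, and it contributes $O(1/L)$ to each integral. This proves (i).

(ii) Take $\delta_0$ small. There are no zeros with $|x_j|\le X+2$: those with $\pi/4\le\rho_j\le3\pi/4$ are excluded by the definition of $N$, and the others by (\ref{inv}). Also $\ell(x)\ll\ep(x)\ll e^{|x|}/L$ for $|x|\le X+2$. At vertical distance $y\ge1$ from $\theta_j$ the Green function of the strip is $O(e^{-y}\sin\rho_j)$, and at vertical distance $y\ge1$ the Poisson kernel is $O(e^{-y})$. Therefore
$$\log|\Lambda(\theta)|\ll Ne^{|\im\theta|}/L\qquad(0\le\re\theta\le\pi,\ |\im\theta|\le X+1).$$
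By (\ref{inv}) this extends to $-\pi/4\le\re\theta\le5\pi/4$. The gradient estimate for harmonic functions gives the same bound for $\Lambda'/\Lambda$ on $W_X$. As $\Lambda(\pi/2)$ is real, $\log(\pm\Lambda)\ll\delta_0$ on $W_X$. Antiperiodicity follows from (\ref{inv}). The last assertions follow from Lemma \ref{LemCauchy} with $e^X=\delta_0L/N$, because $\Lambda'(0)/\Lambda(0)=-E/L$.

(iii) Call the left side $u(\theta)$. Differentiating $T(\theta)T(\theta+\pi)$ and $T(\theta+\pi)T(\theta)$ in $\phi$, and adding, gives
$$u(\theta)+u(\theta+\pi)=\frac{-4i\av{\chi,\partial_\phi B(\theta)\psi}}{(\Lambda+\Lambda_\chi)(\theta)\,(\Lambda+\Lambda_\chi)(\theta+\pi)}.$$
So $u$ is $O(1)$-antiperiodic. From $T(\theta)=T(0)(1-\theta H/L+\cdots)$ and $S(0)=\sigma_1^zT(0)$ we get $u(0)=\av{\chi,\sigma_1^z\psi}$. Conjugation by powers of $T(0)$ shows that this equals $2m\av{\chi,\psi}/L$. The same expansion then gives $u'(0)=i\av{\chi,\partial_\phi H\psi}/L$, and Lemma \ref{LemCauchy} applies.

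(iv) If $\delta_0L/N\ge e^3$, use the bounds on $u(0)$, $u'(0)$ with $\chi=\psi$. Otherwise $L\ll N$, and $|m|+\|\partial_\phi H\|\ll L$.
\end{proof}

The next result expresses derivatives in $\g$ through one value of $\Omega$ at widely separated arguments.

\begin{prop}\label{PropDer}
Suppose $e^X\le\delta_0L/(N+\beta)$ and $2\le Y\le X-1$. Put $X':=X-Y$ and $\theta_\pm:=\pi/2\pm iX'$. Then
\begin{equation}\label{der}
-\frac{\av{\partial_\g H}}{L^2}\quad\text{and}\quad\frac{\av{\partial_\g T(\pi/2)}}{L\,\Lambda(\pi/2)}
\quad\text{both equal}\quad\frac{\Omega(\theta_+,\theta_-)}{i\sinh2X'}+O(e^{-2X-Y}).
\end{equation}
Moreover, for every eigenvector,
\begin{equation}\label{derbound}
|\av{\partial_\g H}|+L\,|\av{\partial_\g T(\pi/2)}|\ll(N+\beta)^2 .
\end{equation}
\end{prop}
\begin{proof}
For $|x|\le X$ we have $\ep_1(x)\le\exp(-e^{X-|x|})\ll e^{-14(X-|x|)}$. Given a function $u$, let $Iu$ be the combination of $\cos\theta$ and $\sin\theta$ that agrees with $u$ at $\theta_\pm$. Its values at $0$ and $\pi/2$ are $O(e^{-X'}\max|u(\theta_\pm)|)$. By Lemma \ref{LemCauchy}, if $u$ is $A$-antiperiodic on $W_{X_1}$ with $X_1\ge X'+1$, then
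\begin{equation}\label{interp}
(u-Iu)(0),\ (u-Iu)(\pi/2)\ll Ae^{2X'-3X_1}.
\end{equation}
Let $v(\xi)$ be the value of $(u-Iu)(\pi/2)$ for $u=\Omega(\cdot,\xi)$. We claim that $v$ is $O(e^{-X-2Y})$-antiperiodic on $W_X$.

If $|\im\xi|=X$, then $\Omega(\cdot,\xi)$ is $O(1)$-antiperiodic on $W_{X-1}$ by (\ref{qKZ}), so $v(\xi)\ll e^{-X-2Y}$ by (\ref{interp}). For $\xi\in\D\cup[-iX,iX]$ and $x=|\im\xi|$, it suffices to prove
\begin{equation}\label{vdef}
v(\xi)+v(\xi+\pi)\ll\ep_1(x)^{1/2}e^{2X'-3x}.
\end{equation}
The left side is $(u-Iu)(\pi/2)$ for $u=\Omega(\cdot,\xi)+\Omega(\cdot,\xi+\pi)$. By antisymmetry and (\ref{qKZ}), $u\ll\ep_1(x)$ at $\pi/2$ and $\theta_\pm$. This gives (\ref{vdef}) for $x\le3$. For $x\ge3$ the same bound holds on the horizontal sides of $W_{x-1}$, and (\ref{qKZ}) gives $u(\theta)+u(\theta+\pi)\ll\ep_1(\im\theta)\le\ep_1(x)^{1/2}\ep_1(\im\theta)^{1/2}$. Thus $u$ is $O(\ep_1(x)^{1/2})$-antiperiodic on $W_{x-1}$. If $x\ge X'+2$, (\ref{vdef}) follows from (\ref{interp}). If $3\le x\le X'+2$, it follows from $u(\pi/2)\ll\ep_1(x)^{1/2}e^{-x}$ and $Iu(\pi/2)\ll\ep_1(x)e^{-X'}$. This proves the claim, and Lemma \ref{LemCauchy} gives $v(0)\ll e^{-2X-2Y}$.

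The functions $\Omega(\theta_\pm,\cdot)$ are $O(1)$-antiperiodic on $W_X$. Applying (\ref{interp}) to them, we see that $\Omega(\pi/2,0)$ differs by $O(e^{-2X-Y})$ from the value at $(\pi/2,0)$ of the interpolant of $\Omega$ in both variables. That interpolant is antisymmetric, and therefore equals
$$\Omega(\theta_+,\theta_-)\frac{\sin(\theta-\xi)}{\sin(\theta_+-\theta_-)}.$$
With (\ref{HF}) this proves (\ref{der}) for $T(\pi/2)$.

Next let $u=\Omega(\cdot,0)$. By (\ref{HF}),
$$u(\theta)+u(\theta+\pi)=\frac{\av{\partial_\g B(\theta)}}{L\,\Lambda(\theta)\Lambda(\theta+\pi)},$$
so $u$ is $O(1)$-antiperiodic on $W_X$ by (\ref{inv}). Since $T(0)$ does not depend on $\g$, we have $u'(0)=-\av{\partial_\g H}/L^2$. Lemma \ref{LemCauchy} gives $u'(0)=u(\pi/2)+O(e^{-3X})$, which completes (\ref{der}).

For (\ref{derbound}) take $e^X=\delta_0L/(N+\beta)$ and $Y=2$. If this gives $X<3$, then $L\ll N+\beta$. In that case we use $\|\partial_\g H\|\ll L^2$, and the bound $\av{\partial_\g T(\pi/2)}\ll L$ that follows from (\ref{HF}).
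\end{proof}

We also need to count eigenvalues. Since $T(0)^L=e^{2im\phi}$ in the sector $m$, we may write $\Lambda(0)^2=e^{4i(m\phi+\pi p)/L}$ with an integer $p\in(-L/4,L/4]$. This splits the sector $m$ into sectors $(m,p)$. Our starting point is the classical free-fermion case.

\begin{lem}\label{LemFree}
Let $\g=\pi/2$. The number of eigenvalues of $H$ below any fixed level is bounded as $L\to\infty$. The ordered eigenvalues in the sector $(m,p)$ converge to the numbers $\mathcal E_{m,s,l+l'}$ with $ms+l-l'=p$, each taken $\varpi(l)\varpi(l')$ times.
\end{lem}
\begin{proof}
Integration by parts gives
$$\frac{\kappa'(0)}{\kappa(0)}=\frac1{2\pi}\int_{-\infty}^\infty\frac{\tanh(x/2)}{\sinh x}\,dx=\frac1\pi.$$
By the Jordan-Wigner transformation \cite{LSM}, a joint eigenbasis of $H$ and $T(0)$ is indexed by the sets of $\nu=L/2+m$ distinct solutions $k$ mod $2\pi$ of $e^{ikL}=(-1)^{\nu-1}e^{2i\phi}$. The eigenvalues are $L^2/\pi-L\sum\cos k$ and $e^{-i\phi+i\sum k}$. For the block of consecutive solutions centered at $2(\phi+\pi s)/L$ we get $p=ms$ and
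$$E=\frac{L^2}\pi-L\cos\frac{2(\phi+\pi s)}L\,\frac{\cos(\pi m/L)}{\sin(\pi/L)}\longrightarrow\mathcal E_{m,s,0}.$$
The sum $-L\sum\cos k$ is least when exactly the $k$ with $\cos k>0$ are chosen. So if $E$ is bounded, the set differs from this choice only within $O(1/L)$ of $\pm\pi/2$. It then arises from a unique block by displacing the two ends according to two partitions, of sizes $l$ and $l'$. This adds $2\pi(l+l')+o(1)$ to $E$ and $l-l'$ to $p$.
\end{proof}

The next proof separates low and high eigenvalues in the manner of \cite{HKS}.

\begin{prop}\label{PropTight}
For each $r>0$ there are $\delta_r,C_r>0$ such that, for all $L$, $\g$ and $\phi$,
$$\sum_\psi e^{\delta_rN-r\Delta}\le C_r.$$
\end{prop}
\begin{proof}
For even $L,M$ let $Z(L,M):=\Tr T(\pi/2)^M$ at $\phi=0$. This is the six-vertex partition function of a rectangular torus, so $Z(L,M)=Z(M,L)$. Since $\Delta\ge-C$, it follows that
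\begin{equation}\label{swap}
Z(L,M)\le e^{CL/M}Z(M,M)\qquad(M\le L).
\end{equation}
The vertex weights are positive and $T(\pi/2)$ is Hermitian, so $\sum_\psi e^{-M\Delta/L}\le Z(L,M)$ for every $\phi$. By (\ref{swap}) and Proposition \ref{PropSize}(i), it suffices to bound $Z(L,L)$.

For $L\ge4$ take an even $M$ with $L/3\le M\le L/2$. The eigenvectors with $\Delta\ge K$ contribute at most $e^{-K/2}Z(L,M)$ to $Z(L,L)$. For a large constant $K$ this is at most $\frac12Z(M,M)$. When $L$ is large, the other eigenvectors have $E\le K+1$. Thus
$$Z(L,L)\le e^C\,\#\{E\le K+1\}+\tfrac12Z(M,M),$$
and $Z(L,L)$ is bounded as soon as $\#\{E\le K+1\}$ is. Conversely, a bound on $Z(L,L)$ bounds $\#\{E\le K+2\}$.

The ordered eigenvalues of $H$ are Lipschitz in $\g$, with derivative $\av{\partial_\g H}$ almost everywhere. By (\ref{derbound}) this is $O(1+\beta^2)$ while $E\le K+2$, and $\beta^2$ is integrable. So there is $h>0$, independent of $L$, such that $\#\{E\le K+1\}$ at $\g$ is at most $\#\{E\le K+2\}$ at $\g'$ whenever $|\g-\g'|\le h$. Starting from Lemma \ref{LemFree}, we cover $[\g_0,\pi/2]$ in finitely many steps.
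\end{proof}

Let $E^L_{m,1}\le E^L_{m,2}\le\cdots$ be the eigenvalues of $H$ in the sector $m$. By Propositions \ref{PropSize} and \ref{PropDer} the functions $\exp(-E^L_{m,k})$ are equicontinuous in $(\g,\phi)$. Every sequence of lengths therefore has a subsequence along which they all converge uniformly. We call the resulting family $E_{m,k}(\g,\phi)\in(-\infty,\infty]$ a {\it limiting spectrum}. By Proposition \ref{PropSize}(iv), the finiteness of $E_{m,k}$ does not depend on $\phi$. By Proposition \ref{PropTight}, if $M$ is even and $M/L\to r$, then
\begin{equation}\label{Zlim}
\Tr_mT(\pi/2)^M\longrightarrow\sum_ke^{-rE_{m,k}},
\end{equation}
and this may be summed over $m$.

Conjugation by $\exp(ih\sum_jj\sigma_j^z/L)$ turns $H(\phi+h)$ into the operator (\ref{H}) with each $\sigma_j^\pm\sigma_{j+1}^\mp$ multiplied by $e^{\mp2ih/L}$, and it preserves the labels $(m,p)$. The new operator is $H+hJ+O(h^2)$ in norm, where $J$ is the average of the conjugates of $\partial_\phi H$ under the powers of $T(0)$. By the min-max principle, for any orthonormal $\chi_1,\dots,\chi_k$ in the sector,
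\begin{equation}\label{KyFan}
\sum_{j\le k}E^L_{m,j}(\phi+h)\le\sum_{j\le k}\av{\chi_j,(H+hJ)\chi_j}+Ckh^2.
\end{equation}
In particular the sum of the $k$ lowest eigenvalues is {\it semiconcave} in $\phi$, meaning that it becomes concave when $Ck\phi^2$ is subtracted. This also holds in each sector $(m,p)$, and it passes to the limit. So, for fixed $\g$, all finite $E_{m,k}$ are differentiable in $\phi$ outside a countable set.

We can now prove
\begin{thm}\label{ThmHJ}
Fix a limiting spectrum and $\g<\pi/2$, and let $\phi$ be a point at which all finite $E_{m,j}(\g,\cdot)$ are differentiable. Suppose $E_{m,k}<\infty$, and let $\psi$ be the eigenvector for $E^L_{m,k}$. Then, along the subsequence,
$$\lim\av{\partial_\g H}=-\lim\frac{L\av{\partial_\g T(\pi/2)}}{\Lambda(\pi/2)}=\frac14(\partial_\phi E_{m,k})^2-m^2.$$
Consequently $E_{m,k}$ is locally Lipschitz where it is finite, and almost everywhere there
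\begin{equation}\label{HJ}
\partial_\g E_{m,k}=\frac14(\partial_\phi E_{m,k})^2-m^2.
\end{equation}
\end{thm}
\begin{proof}
Here constants may depend on $\g,m,k$, but not on $Y$. We use Proposition \ref{PropDer} with $X=\log L-C_1$, for a constant $C_1$ chosen below. We let $L\to\infty$ and then $Y\to\infty$. By (\ref{Rinf}),
\begin{equation}\label{OmS}
\Omega(\theta_+,\theta_-)=\frac i2\sum_\chi\frac{\av{\psi,S(\theta_+)\chi}\av{\chi,S(\theta_-)\psi}}{\Lambda(\theta_+)\Lambda(\theta_-)}+o(1),
\end{equation}
where $\chi$ runs over the eigenvectors in the sector $m$.

We first discard most terms. With $\delta$ as in (\ref{comm}), call $\chi$ {\it close} if the integral of $|\Lambda_\chi-\Lambda|^2$ over the strip $0\le\re\xi\le\pi$ is at most $L^{-\delta}$. Apply (\ref{comm}) to $\psi$, square, and integrate over half of the strip. This gives
$$\sum_\chi|\av{\chi,S(\theta_\pm)\psi}|^2\iint_{\mp\im\xi>0}|\Lambda_\chi-\Lambda|^2\ll e^{-2\delta X'}.$$
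If $\chi$ is not close, one of its two integrals is at least $L^{-\delta}/2$. Since $S(\theta_\pm)^*=-S(\theta_\pm)$ and $\|S(\theta_\pm)\|\le2$, the Cauchy-Schwarz inequality shows that such $\chi$ contribute $o(1)$ to (\ref{OmS}).

Now let $\chi$ be close. Then $\Lambda_\chi-\Lambda\to0$ uniformly for $\pi/4\le\re\theta\le3\pi/4$. Put $e^{X_0}=\delta_0L/N$, with $N$ the size of $\psi$. By (\ref{inv}) and Proposition \ref{PropSize}(ii), $\Lambda_\chi$ has no zeros in the strip with $|\im\theta|\le X_0$, and $|\Lambda_\chi(\pi/2\pm iX_0)|\ge1/2$. Formula (\ref{PJ}) for $\Lambda_\chi$ at these two points gives
$$\sum_je^{X_0-|x_j|}\sin\rho_j+\int_{|x|>X_0}|\ell(x)|\,e^{X_0-|x|}dx\ll1 .$$
So $\chi$ has bounded size. By Proposition \ref{PropTight} there are boundedly many close $\chi$, and we choose $C_1$ so that Propositions \ref{PropSize}(ii) and \ref{PropDer} apply to all of them. They have the same sign as $\psi$.

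The function $u=\log(\Lambda_\chi/\Lambda)$ is $O(1)$-antiperiodic, and tends to $0$ at $\pi/2\pm i(X-y)$ for each fixed $y\ge1$. Lemma \ref{LemCauchy} gives $L|u(0)|+L|u'(0)|\ll e^{-2y}+o(1)$. Hence $u(0)$ and $u'(0)$ are $o(1/L)$. Thus the eigenvalue of $H$ on $\chi$ tends to $E_{m,k}$. Also $\Lambda_\chi(0)=\Lambda(0)$ for large $L$, since their ratio is an $L$-th root of unity. So (\ref{Smat}) applies, and $\av{\chi,\partial_\phi H\psi}=\av{\chi,J\psi}$.

Write $E':=\partial_\phi E_{m,k}$. We claim that on the span of the eigenvectors whose eigenvalues tend to $E_{m,k}$, the compression of $J$ is $E'+o(1)$. Let $k_0$ be the least index of these eigenvectors. In (\ref{KyFan}) take the first $k_0-1$ eigenvectors, followed by any unit vector $\chi_{k_0}$ of the span. Letting $L\to\infty$, and then $h\to0$ from either side, shows that $\sum_{j\le k_0}\av{\chi_j,J\chi_j}$ tends to $\sum_{j\le k_0}\partial_\phi E_{m,j}$. The same holds with $k_0-1$ in place of $k_0$. Subtracting proves the claim, because $E_{m,k}-E_{m,k_0}$ has a minimum at $\phi$ and so has derivative zero.

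For close $\chi$ we therefore have $\av{\chi,\partial_\phi H\psi}=E'\av{\chi,\psi}+o(1)$. Substituting (\ref{Smat}) in (\ref{OmS}) gives
\begin{align*}
\Omega(\theta_+,\theta_-)&=\frac i{2L^2}\prod_\pm(2m\cos\theta_\pm+iE'\sin\theta_\pm)+O(e^{-4Y})+o(1)\\
&=-\frac{i\,e^{2X'}}{8L^2}(E'^2-4m^2)+O(e^{-4Y})+o(1).
\end{align*}
By (\ref{der}), both quantities in the theorem equal $E'^2/4-m^2+O(e^{-Y})+o(1)$. This proves the first assertion.

For the second, write $E^L_{m,k}(\g_2,\phi)-E^L_{m,k}(\g_1,\phi)$ as the integral of $\av{\partial_\g H}$, and use dominated convergence, justified by (\ref{derbound}). This gives the integrated form of (\ref{HJ}) for almost every $\phi$. Its right side is locally bounded by Proposition \ref{PropSize}(iv).
\end{proof}

\section{A uniqueness theorem}

The functions (\ref{parab}) solve (\ref{HJ}). However, Lipschitz solutions of such an equation are not determined by their initial values, and new eigenvalues might enter from $+\infty$. We exclude both possibilities by exchanging the periods of the torus. We begin with a lemma.

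\begin{lem}\label{LemAn}
For every limiting spectrum and every $m$, the function
$$\mathcal D(z,\phi):=\prod_k\big(1-ze^{-E_{m,k}(\g,\phi)}\big)$$
extends holomorphically to $z\in\C$, $|\im\phi|<1/2$, and the extension is continuous in $\g$.
\end{lem}
\begin{proof}
The function $E_{m,1}$ is $\pi$-periodic and semiconcave in $\phi$, with a constant independent of $m$. So $\partial_\phi E_{m,1}\ll1$. By (\ref{HJ}) and Lemma \ref{LemFree}, $E_{m,1}$ is finite for all $\g$, and $E_{m,1}\ge\pi m^2/2-C$. This holds for every limiting spectrum. Hence, for fixed $m$ and all large $L$, every eigenvector in the sector $m$ has $\Delta\ge\pi m^2/2-C$.

For a positive integer $r$ put $p_r(\phi):=\sum_ke^{-rE_{m,k}}$. By (\ref{Zlim}) and (\ref{trace}), its coefficient of $e^{2im'\phi}$ is a limit of partition functions of $L\times rL$ tori with fluxes $2m$, $2m'$. Exchanging the periods, we bound these by $\Tr_{m'}T(\pi/2)^L$ for the chain of length $rL$ at $\phi=0$. Use the lower bound for $\Delta$ on half of the $L$ factors and (\ref{swap}) on the rest. The coefficient is then at most $\exp(Cr-\pi m'^2/4r)$. So $p_r$ is entire, and $|p_r|\le C^r$ for $|\im\phi|\le1$.

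Write $\mathcal D=\exp(-\sum p_rz^r/r)=\sum d_r(\phi)z^r$. Then $|d_r|\le C^r$ for $|\im\phi|\le1$, and $|d_r|\le p_1^r/r!$ for real $\phi$. The three lines theorem gives $|d_r|\le C^r/\sqrt{r!}$ for $|\im\phi|\le1/2$, uniformly in $\g$. Continuity in $\g$ holds for real $\phi$, and extends by Vitali's theorem.
\end{proof}

\begin{thm}\label{ThmSpec}
For every $0<\g\le\pi/2$ and real $\phi$, the ordered eigenvalues of $H$ in the sector $(m,p)$ converge, as $L\to\infty$, to the numbers $\mathcal E_{m,s,l+l'}(\g,\phi)$ with $ms+l-l'=p$, each taken $\varpi(l)\varpi(l')$ times.
\end{thm}
\begin{proof}
We show in order that (i) every limiting spectrum contains the stated numbers, (ii) it contains no others, and (iii) they lie in the stated sectors $(m,p)$.

{\it Proof of (i).} Fix $\mathcal E=\mathcal E_{m,s,l}$, and let $\mu$ be its stated multiplicity summed over $p$. Consider the set of $\g$ for which, for every $\phi$, at least $\mu$ of the $E_{m,k}(\g,\phi)$ equal $\mathcal E(\g,\phi)$. This set is closed and contains $\pi/2$. It suffices to show that if it contains $\g_*>\g_0$, then it contains an interval to the left of $\g_*$.

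Choose $\phi_*$ where the multiplicity of $\mathcal E(\g_*,\cdot)$ is least. Then there is a range of indices $k_0\le k\le k_1$, at least $\mu$ in number, such that $v_k:=E_{m,k}-\mathcal E$ vanishes for $\g=\g_*$ and $\phi$ near $\phi_*$. Near $(\g_*,\phi_*)$ these eigenvalues are separated by gaps from the others. Along the lines on which $(\phi+\pi s)/(\pi-\g)$ is constant, (\ref{HJ}) becomes
\begin{equation}\label{char}
\frac{dv_k}{d\g}=\frac14(\partial_\phi v_k)^2.
\end{equation}
In particular $v_k\le0$ for $\g\le\g_*$, near $(\g_*,\phi_*)$.

The sum $E_{m,1}+\dots+E_{m,k_1}$ is a contour integral of $(\log z)\,\partial_z\mathcal D/\mathcal D$. By Lemma \ref{LemAn} its second $\phi$-derivative is locally bounded. Subtracting a semiconcave partial sum, we see that $V_k:=v_k+\dots+v_{k_1}$ is semiconvex in $\phi$. Thus, with a local constant $C$, at points of differentiability and for small $|h|$,
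$$0\ge V_k(\phi+h)\ge V_k(\phi)+h\,\partial_\phi V_k(\phi)-Ch^2.$$
Optimizing in $h$ gives $(\partial_\phi V_k)^2\ll|V_k|\le|V_{k_0}|$ in a smaller neighborhood. Hence $(\partial_\phi v_k)^2\ll|V_{k_0}|$ for each $k$, and (\ref{char}) gives $dV_{k_0}/d\g\ll|V_{k_0}|$ along almost every line. By Gronwall's inequality $V_{k_0}=0$, so all the $v_k$ vanish.

For $\g$ slightly below $\g_*$, the function $\mathcal D(\cdot,\phi)$ therefore vanishes to order at least $\mu$ at $e^{\mathcal E(\g,\phi)}$, for $\phi$ in an interval. By Lemma \ref{LemAn} it does so for every real $\phi$, as required. Where different functions (\ref{parab}) cross, their multiplicities add, by continuity.

{\it Proof of (ii).} Call the remaining finite eigenvalues {\it extra}. Let $x(r)$ be the sum of $e^{-rE}$ over the extra eigenvalues in all sectors, at $\phi=0$. By (\ref{Zlim}) and (\ref{Poisson}),
$$x(r)=\lim Z(L,M)-\sum_{m,m'}Z_{m,m'}(\g,ir)\qquad(M/L\to r).$$
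The last sum is invariant under $r\to1/r$, and $Z(L,M)=Z(M,L)$. So $x(1/2)=\tilde x(2)$, where $\tilde x$ belongs to a limiting spectrum for lengths $M\sim L/2$.

Let $y(\g)$ be the supremum of $x(1)$ over all limiting spectra, that is,
$$y(\g)=\limsup Z(L,L)-\sum_{m,m'}Z_{m,m'}(\g,i).$$
This is continuous, because $\partial_\g Z(L,L)\ll1+\beta^2$ by (\ref{derbound}) and Proposition \ref{PropTight}. If $y(\g)<1/e$, then every extra eigenvalue of every limiting spectrum exceeds $1$, and
$$x(1)\le x(1/2)=\tilde x(2)\le\tilde x(1)/e\le y(\g)/e.$$
This forces $y(\g)=0$. As $y(\pi/2)=0$, we conclude that $y$ vanishes identically.

Finally, the mean over $\phi$ of $\Tr T(\pi/2)^L$ equals $\Tr_0T(\pi/2)^L$ at $\phi=0$, again by exchanging the periods. The stated eigenvalues alone satisfy the limit of this identity, since $Z_{m,0}(\g,i)=Z_{0,m}(\g,i)$. So there are no extra eigenvalues for almost every $\phi$, and by continuity there are none for any $\phi$.

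{\it Proof of (iii).} Pass to a subsequence along which the eigenvalues in each sector $(m,p)$ converge, as before. Let $\mu_p(\g,\phi)$ be the number of these limits that equal $\mathcal E_{m,s,l}$. It is locally constant except where $\mathcal E_{m,s,l}$ meets another $\mathcal E_{m,s',l'}$. This requires $s'\ne s$ and
$$\phi=-\frac\pi2(s+s')+(\pi-\g)\frac{l'-l}{s-s'}.$$
If $\g/\pi$ is irrational, exactly two of the functions meet at such a point, and they have different slopes.

Take a level that is not a limiting eigenvalue at the crossing point. The sum of the limits below this level is semiconcave in each sector $(m,p)$, and its total over $p$ is smooth by (i) and (ii). So each of these sums is also semiconvex, and hence differentiable. Using levels just above and below the crossing, we find that in each sector both the number of limits passing through the crossing and the sum of their slopes are the same on its two sides. Therefore $\mu_p$ does not jump. It follows that $\mu_p$ is constant off the crossings, and Lemma \ref{LemFree} gives its value.
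\end{proof}

\section{The excess cluster number}

We return to the tori $\Z^2/n\Gamma$ of modulus $\tau$.

\begin{thm}\label{ThmQ}
Let $0<Q<4$. Then $\mathcal Z(Q,\tau)>0$, and as $n\to\infty$ the function $Q^{-V/2}e^{-2Vf(\g)}Z_n(Q)$ and its derivative in $Q$ converge to $\mathcal Z(Q,\tau)$ and $\partial_Q\mathcal Z(Q,\tau)$. In the self-dual random-cluster model,
\begin{equation}\label{mean}
\mathbb E\Big(\NC+\frac12\NB\Big)=\Big(\frac12-f'(\g)\cot\g\Big)V+Q\,\partial_Q\log\mathcal Z(Q,\tau)+o(1).
\end{equation}
\end{thm}
\begin{proof}
Constants may now depend on $Q$ and $\Gamma$. The left side of (\ref{trace}) and its derivative in $\g$ are
$$\sum_\psi\Lambda(0)^{-t}\Lambda(\pi/2)^M\qquad\text{and}\qquad M\sum_\psi\Lambda(0)^{-t}\Lambda(\pi/2)^{M-1}\av{\partial_\g T(\pi/2)}.$$
By (\ref{derbound}) and Proposition \ref{PropTight}, the eigenvectors with $N\ge K$ contribute $O(e^{-\delta K})$ to either sum, uniformly in $n$ and $\phi$.

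If $N$ is bounded, then so is $p$, and $\Lambda(0)=\pm e^{2i(m\phi+\pi p)/L}$ with the sign of $\Lambda(\pi/2)$. The signs cancel because $t+M$ is even. By Theorem \ref{ThmSpec} the first sum tends to (\ref{Poisson}). Outside a countable set of $\phi$ no two of the functions $\mathcal E_{m,s,l}$ cross, and each of them satisfies (\ref{HJ}). For such $\phi$, Theorem \ref{ThmHJ} shows that the second sum tends to the derivative of (\ref{Poisson}) in $\g$. Taking Fourier coefficients, we obtain by bounded convergence
$$Z^{(n)}_{m,m'}\to Z_{m,m'},\qquad\partial_\g Z^{(n)}_{m,m'}\to\partial_\g Z_{m,m'}.$$

Since $m\ll N$, both $Z^{(n)}_{m,m'}$ and its derivative are $O(e^{-\delta|m|})$. The medial torus also has a vertical period proportional to $n$. Exchanging rows and columns gives the same bound in terms of the flux across that period, which is a fixed linear form in $m,m'$, independent of $m$. Hence both are $O(e^{-\delta(|m|+|m'|)})$. We may therefore pass to the limit in Proposition \ref{PropBKW} and in its derivative.

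For positivity, evaluate (\ref{wj}) and its second derivative at $x=0$. We find that $\sum2^jw_j$ has the positive limit $\sum Z_{m,m'}$, and that $\sum j2^jw_j=\sum4d^2Z^{(n)}_{m,m'}$ is bounded. So $\sum_{j\le j_0}w_j$ is bounded below for some $j_0$, and then so is the normalized partition function. Finally (\ref{mean}) follows on applying $Q\partial_Q=-\frac12\cot\g\,\partial_\g$ to $\log Z_n(Q)$.
\end{proof}

\begin{thm}\label{ThmMain}
For critical bond percolation on $\Z^2/n\Gamma$, as $n\to\infty$,
$$\mathbb E\,\NC=\frac{3\sqrt3-5}2\,V+b(\tau)+o(1),$$
where $b(\tau)=\partial_Q\mathcal Z(1,\tau)$. Explicitly, with $d=\gcd(m,m')$,
\begin{multline}\label{b}
b(\tau)=\frac{\sqrt3}{8\pi}+\sum_{m,m'}Z_{m,m'}(\pi/3,\tau)\\
\times\Big(\frac{(-1)^d}2+\frac d{\sqrt3}\sin\frac{2\pi d}3-\frac{|m\tau+m'|^2}{2\sqrt3\im\tau}\cos\frac{2\pi d}3\Big).
\end{multline}
\end{thm}
\begin{proof}
Take $Q=1$, so that $\g=\pi/3$, $Z_n(1)=4^V$ and $\mathbb E\,\NB=V$. By Theorem \ref{ThmQ}, $(2e^{-f})^{2V}$ has the positive limit $\mathcal Z(1,\tau)$, which must therefore be $1$. So (\ref{mean}) reads
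$$\mathbb E\,\NC=-\frac{f'(\pi/3)}{\sqrt3}\,V+\partial_Q\mathcal Z(1,\tau)+o(1).$$
Since $\frac34+\sinh^2(x/3)=\sinh x/(4\sinh(x/3))$,
$$f'(\pi/3)=\frac4\pi\int_{-\infty}^\infty\Big(\frac{\sqrt3}2+\frac x\pi\sinh\frac{2x}3\Big)\frac{\sinh(x/3)}{\sinh2x}\,dx-\frac{\sqrt3}2=\frac{5\sqrt3-9}2.$$
Here we used $\int_{-\infty}^\infty\frac{\sinh\alpha x}{\sinh2x}dx=\frac\pi2\tan\frac{\pi\alpha}4$ and its derivative in $\alpha$. This gives the coefficient of $V$.

At $\g=\pi/3$ we have $\partial_Q=-\partial_\g/(2\sqrt3)$ and
$$\partial_\g Z_{m,m'}=\Big(\frac{|m\tau+m'|^2}{\im\tau}-\frac3{4\pi}\Big)Z_{m,m'}.$$
Differentiating (\ref{ZCG}) and using $\mathcal Z(1,\tau)=1$ gives (\ref{b}).
\end{proof}

\begin{rem}\rm
The series (\ref{b}) converges rapidly. For the $n\times n$ and $n\times2n$ tori it gives $b(i)=0.883576\ldots$ and $b(2i)=0.991781\ldots$, the values predicted in \cite{KZ, ZLK}. The limit depends on $\Gamma$ only through the class of $\tau$ under SL$_2(\Z)$. In particular it does not depend on the orientation of the lattice relative to the periods.
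\end{rem}

\begin{rem}\rm
Kleban and Ziff also predict the constant terms of the higher cumulants of $\NC+\NB/2$, and expect $b(\tau)$ to be the same on other lattices. We do not prove these statements. The first would require control of higher derivatives in $\g$, while Proposition \ref{PropDer} treats only the first derivative.
\end{rem}

\end{document}
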